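\documentclass[11pt]{article}
\usepackage[left=3cm,right=3cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\Xe}{\mathfrak X_{ex}}
\newcommand{\U}{\mathcal U}
\newcommand{\Hel}{\mathcal H}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F_2}
\newcommand{\spin}{\mathfrak s}
\DeclareMathOperator{\SDiff}{SDiff}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\inte}{int}

\title{Casimirs of 3D hydrodynamics that are stable in the energy norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

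\begin{document}
\maketitle

\begin{abstract}
On every closed three-dimensional manifold we construct Casimir functions of the group of volume-preserving diffeomorphisms that are independent of the helicity and survive perturbations which are small only in $L^p$, $p>3/2$. They are $L^p$-continuous at each exact divergence-free field whose closed lines fill a set of zero volume, and their oscillation at any other field is bounded by the flux of the closed lines. We deduce that every coadjoint orbit is nowhere dense in its helicity level set in $L^p$ for $3/2<p<\infty$. Thus the density conjecture of Arnold and Khesin fails in the norm of magnetic energy, or enstrophy; previously this was known in the $C^1$ norm. It also follows that the Euler flow is locally non-mixing in $H^1$, and that generic magnetic fields carry an obstruction to relaxation which no reconnection of small energy removes. The proofs combine the Upsilon invariant and the torsion order of knot Floer homology with a dyadic decomposition of tangles and Rokhlin's lemma.
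\end{abstract}

\section{Introduction}

Let $M$ be a closed, connected, oriented Riemannian three-manifold with volume form $d\mu$. We write $\Xe$ for the space of smooth vector fields $w$ such that the $2$-form $\omega=i_wd\mu$ is exact. The vorticity $w=\curl v$ of a solution of the Euler equations
\begin{equation}\label{eq:euler}
\partial_tv+\nabla_vv=-\nabla P\,,\qquad {\rm div}\,v=0\,,
\end{equation}
is transported by the fluid, and so is the magnetic field of a perfectly conducting plasma. Such a field never leaves its {\it coadjoint orbit} $\{\Phi_*w:\Phi\in\SDiff(M)\}$, where $\SDiff(M)$ is the group of volume-preserving diffeomorphisms. Functions on $\Xe$ that are constant on these orbits are called {\it Casimirs}. The basic example is the {\it helicity}
$$
\Hel(w)=\int_M\alpha\wedge\omega\,,\qquad d\alpha=\omega\,.
$$

Arnold and Khesin~\cite[Section I.9]{AK} made two related conjectures. The first is that the helicity is the only Casimir of integral type. For functionals whose derivative has a continuous kernel, this was proved by Kudryavtseva~\cite{Ku} for flows with a cross section, by Enciso, Peralta-Salas and Torres de Lizaur~\cite{EPT} for $C^1$ fields, and by Khesin, Peralta-Salas and Yang~\cite{KPY} for smooth fields. The second is that, in a suitable topology, the closure of a coadjoint orbit may contain an open piece of a level set of $\Hel$. Cardona, Chaidez and Torres de Lizaur~\cite{CCT} showed that this never happens in the $C^1$ topology.

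The topology of physical interest is much weaker. The quantity $\|w\|_{L^2}^2$ is the energy of a magnetic field, or the enstrophy of a flow, and the Woltjer--Taylor theory of relaxation~\cite{Wo,Ta} rests on the idea that small reconnections erase all topological information except the helicity. In this paper we show that infinitely many other Casimirs withstand all perturbations of small energy.

To state the result, let ${\rm Per}(w)$ be the union of the nonconstant closed orbits of $w$, let $T(x)$ be the minimal period of $x\in{\rm Per}(w)$, and let
$$
\Pi(w):=\int_{{\rm Per}(w)}\frac{d\mu(x)}{T(x)}
$$
be the total flux of the closed lines. It is finite, because the periods are bounded away from zero~\cite{Yo}. It vanishes whenever all closed orbits are nondegenerate, and hence for generic fields. The zero set of $w$ may be arbitrary. We write $\|\cdot\|_p$ for the $L^p$ norm.

\begin{theorem}\label{T:main}
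There is a family of Casimirs $\U_s:\Xe\to\R$, $s>0$, with the following properties for every $p\in(3/2,\infty)$.
\begin{enumerate}
\item There is $C=C(p)$ such that for every $w\in\Xe$
$$
\limsup_{\|w'-w\|_p\to0}|\U_s(w')-\U_s(w)|\le C\,s\,\Pi(w)\,.
$$
In particular, $\U_s$ is $L^p$-continuous at every field with $\Pi(w)=0$.
\item There is $c=c(M,p)>0$ such that $\|w\|_p\ge c\,s^{-1}\min\{1,|\U_s(w)|\}$ for all $w\in\Xe$.
\item No $\U_s$ is a function of the helicity, even on the set $\{\Pi=0\}$. Moreover, let $\mathcal O$ be a nonempty $L^p$-open subset of a level set of $\Hel$. Then there are $w_0\in\mathcal O$, $c_0>0$ and, for all large $s$, fields $w_s\in\mathcal O$ with
$$
\Pi(w_s)=\Pi(w_0)\,,\qquad \U_s(w_s)\ge\U_s(w_0)+c_0\,s^{3/2}\,.
$$
\end{enumerate}
\end{theorem}

The gap $s^{3/2}$ in the third statement outgrows the oscillation allowed by the first. This decides the second conjecture in all these norms.

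\begin{corollary}\label{C:orbits}
Let $3/2<p<\infty$. Every nonempty $L^p$-open subset of a helicity level set contains two fields with $L^p$-neighborhoods $\mathcal O_1,\mathcal O_2\subset\Xe$ such that no coadjoint orbit meets both $\mathcal O_1$ and $\mathcal O_2$. In particular, every coadjoint orbit is nowhere dense in its helicity level set in the $L^p$ topology.
\end{corollary}

Khesin, Kuksin and Peralta-Salas~\cite{KKP,KKP2} proved that the Euler flow is non-mixing in the $C^k$ norm of the velocity for $k>4$, and locally so near certain steady states for $k>10$. Lower regularity was posed as a problem in~\cite[Problem 31]{KMS}, and Cardona and Torres de Lizaur~\cite{CT} reached the $C^1$ norm of the velocity. We obtain a local statement in $H^1$.

\begin{corollary}\label{C:euler}
Let $3/2<p<\infty$, and let $v$ be a smooth divergence-free field that is not a steady solution of~\eqref{eq:euler}. Arbitrarily $W^{1,p}$-close to $v$ there are two smooth divergence-free fields, with the same kinetic energy and helicity as $v$, which have $W^{1,p}$-neighborhoods that are not joined by any smooth solution of~\eqref{eq:euler}.
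\end{corollary}

The last corollary concerns the minimization of magnetic energy along an orbit~\cite{Ar}, \cite[Chapter III]{AK}.

\begin{corollary}\label{C:relax}
Let $W\in\Xe$ and $h=\Hel(W)$. For each $w$ in an $L^2$-open and $L^2$-dense subset of $\Hel^{-1}(h)$ there is $\delta>0$ such that
$$
\|\Phi_*w'-W\|_2\ge\delta\qquad\text{whenever }\ \|w'-w\|_2<\delta\ \text{ and }\ \Phi\in\SDiff(M)\,.
$$
In particular, for an open and dense set of fields of zero helicity, the energy along the orbit has a locally uniform positive lower bound. On the round sphere $S^3$, for an open and dense set of fields of any given helicity, it exceeds the Woltjer--Taylor minimum by a locally uniform amount.
\end{corollary}

Other Casimirs independent of the helicity are known. The Ruelle invariant and the local invariants of zeros and closed orbits used in~\cite{CCT} involve derivatives of $w$. The spectral invariants of~\cite{CT} are defined for fields of contact type. Neither kind of structure survives an $L^p$-small perturbation. The asymptotic crossing number of Freedman and He~\cite{FH} and the trunkenness of Dehornoy and Rechtman~\cite{DR} are defined as infima, and we know of no lower bound for them, beyond the helicity, that is stable in $L^p$. Quasimorphisms of $\pi_1(M)$ can be averaged along flows~\cite{Po}, but they give nothing on $S^3$ or $\mathbb T^3$. Finally, the leading asymptotics of the signature, of other concordance invariants and of Vassiliev invariants along ergodic flows are all functions of the helicity~\cite{GG,Ba,BM}.

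Our invariants lie below this leading order. We replace $w$ by a link with $N$ strands per unit of flux, and evaluate the function $\Upsilon(t)$ of Ozsv\'ath, Stipsicz and Szab\'o~\cite{OSS} at $t$ of order $1/N$. This scale is suggested by Chen's inequality for cables~\cite{Ch}. A band move then changes $\Upsilon$ by $O(1/N)$, so cutting the link along a sphere costs only the flux through that sphere. A tangle of small $L^p$ norm may have on the order of $N^2$ crossings. However, we show that its torsion order, in the sense of Juh\'asz, Miller and Zemke~\cite{JMZ}, is a small multiple of $N$, and that for this reason it contributes to $\Upsilon$ a function which is {\it exactly linear} in $t$. A second difference of $\Upsilon$ does not see it. It remains to cover $M$ by long thin flow boxes of small total flux, much as in~\cite{BLR}.

We do not know whether $\U_s$ is continuous at fields with $\Pi(w)>0$, and the case $p=3/2$ is left open. For $p<3/2$ the helicity itself is discontinuous, and so is $\U_s$ (Remark~\ref{R:sharp}).

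The plan is as follows. In Section~\ref{S:main} we define $\U_s$ and prove the main theorem modulo four propositions. Section~\ref{S:knots} contains the knot theory, and the four propositions are proved in Sections~\ref{S:disc} and~\ref{S:fields}. In Section~\ref{S:cor} we derive the corollaries.

\section{The new Casimirs and proof of the main theorem}\label{S:main}

Links are oriented and piecewise smooth, and all band moves respect orientations. We write $\ell(L)$ for the number of components of $L$, and $\kappa$ for the total curvature, exterior angles at corners included. In Section~\ref{S:knots} we recall the construction of a function $\Upsilon_K:[0,2]\to\R$ for null-homologous knots $K\subset M$, and check the following.

\begin{lemma}\label{L:ups}
The function $\Upsilon_K$ is invariant under orientation-preserving diffeomorphisms of $M$ and vanishes for the unknot. If $K$ and $K'$ are related by $b$ band moves, then $|\Upsilon_K(t)-\Upsilon_{K'}(t)|\le tb/2$. If $J$ is a knot in $S^3$, then $\Upsilon_{K\#J}=\Upsilon_K+\Upsilon_J$, where $\Upsilon_J$ is the invariant of {\rm\cite{OSS}}.
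\end{lemma}

For each nonempty null-homologous link $L$ we fix a knot $L^\sharp$ obtained from it by $\ell(L)-1$ band moves. For the empty link we take the unknot. Set
$$
\Delta_t(L):=\Upsilon_{L^\sharp}(2t)-2\Upsilon_{L^\sharp}(t)\,,\qquad 0\le t\le1\,.
$$
On knots, $b$ band moves change $\Delta_t$ by at most $2tb$. Hence a different choice of $L^\sharp$ changes $\Delta_t(L)$ by at most $4t\,\ell(L)$.

\begin{definition}\label{D:disc}
Let $N$ run through a sequence of real numbers tending to $\infty$. A family of null-homologous links $L_N\subset M$ is a {\it discretization} of $w\in\Xe$ if:
\begin{enumerate}
\item[(D1)] for each continuous $F:TM\to\R$ that is positively homogeneous of degree one on the fibers,
$$
\frac1N\int_{L_N}F(\dot\gamma)\,dt\longrightarrow\int_MF(w)\,d\mu\,;
$$
\item[(D2)] $\displaystyle\lim_{r\to0}\,\limsup_{N}\,\sup_{x\in M}\,\frac1N\,\kappa\big(L_N\cap B_r(x)\big)=0$;
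\item[(D3)] $\ell(L_N)=o(N)$.
\end{enumerate}
We define
$$
\U_s(w):=\sup\ \limsup_{N}\ \Delta_{s/N}(L_N)\,,
$$
where the supremum is taken over all discretizations of $w$, along all sequences.
\end{definition}

The right-hand side of (D1) depends only on the $2$-form $\omega$, and we freely identify fields with their $2$-forms. A change of metric, or a diffeomorphism, changes the local curvature by at most a constant multiple of the local curvature plus the local length. So, given (D1), condition (D2) may be checked in any metric. Therefore $\Phi\in\SDiff(M)$ maps discretizations of $w$ to discretizations of $\Phi_*w$, and by Lemma~\ref{L:ups} and (D3), $\U_s$ is a Casimir. For now it takes values in $[-\infty,\infty]$.

\begin{proposition}\label{P:exist}
Every $w\in\Xe$ has a discretization along any given sequence $N\to\infty$. Furthermore, $\U_s(0)=0$.
\end{proposition}

Fix $p\in(3/2,\infty)$ and write $Q_a=[-a,a]^3$. A {\it chart} is an orientation-preserving embedding $\psi:Q_5\to M$, and its {\it core} is $\psi(\inte Q_1)$. Using the Euclidean metric of the cube, we put
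$$
\|w\|_\psi:=\|\psi^*\omega\|_{L^p(Q_5)}\,.
$$
The key point is the following estimate, whose constants do not depend on the chart.

\begin{proposition}\label{P:key}
There are $c_1,C_1>0$, depending only on $p$, with the following property. If $w,w'\in\Xe$ coincide outside the core of a chart $\psi$, and $\|w\|_\psi,\|w'\|_\psi\le\eta\le c_1/s$, then
$$
\U_s(w')\le\U_s(w)+C_1s\,\eta\,.
$$
\end{proposition}

We will apply it to very long and thin charts.

\begin{proposition}\label{P:cover}
For every $w\in\Xe$ and $\epsilon>0$ there are finitely many charts $\psi_j$, whose cores cover $M$, such that $\|w\|_{\psi_j}\le\epsilon$ for all $j$ and $\sum_j\|w\|_{\psi_j}\le C_2\,\Pi(w)+\epsilon$. The constant $C_2$ is absolute.
\end{proposition}

The last proposition shows that $\U_s$ is not trivial. By a {\it copy} of a $2$-form supported in a cube we mean its push-forward by an orientation-preserving embedding of that cube.

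\begin{proposition}\label{P:model}
There is a closed $2$-form $\Omega$, compactly supported in an open cube, with zero helicity and no closed lines, that has the following property. Suppose that $w$ vanishes on the image of a chart. Let $\Omega_1,\dots,\Omega_m$ be copies of $\Omega$ placed in disjoint cubes inside its core, and let $\tilde w$ correspond to $\omega+s^{-1}\sum_i\Omega_i$. Then $\U_s(\tilde w)\ge\U_s(w)+2m$.
\end{proposition}

\bigskip
\noindent{\bf Proof of the main theorem.} We first pass from local to global perturbations.

\begin{lemma}\label{L:chain}
Let $\psi_1,\dots,\psi_m$ be charts whose cores cover $M$. There is a constant $A$, depending on these charts and on $p$, with the following property. If the numbers $\eta_j:=\|w\|_{\psi_j}+A\|w'-w\|_p$ are all at most $c_1/s$, then
$$
\U_s(w)-C_1s\sum_j\eta_j\ \le\ \U_s(w')\ \le\ \U_s(w)+C_1s\sum_j\eta_j\,.
$$
\end{lemma}

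\begin{proof}
By elliptic regularity, $\omega'-\omega=d\beta$ for a smooth $\beta$ with $\|\beta\|_p\le C\|w'-w\|_p$. Let $\{\chi_j\}$ be a partition of unity subordinate to the cores, and put $\omega_j=\omega+d\big((\chi_1+\dots+\chi_j)\beta\big)$. Then $\omega_0=\omega$, $\omega_m=\omega'$, and $\|\omega_j-\omega\|_p\le C'\|w'-w\|_p$. The forms $\omega_{j-1}$ and $\omega_j$ coincide outside the core of $\psi_j$. For a suitable $A$, both have $\psi_j$-norm at most $\eta_j$. Apply Proposition~\ref{P:key} to each step, in both directions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Given $w$ and $s$, cover $M$ by the cores of charts with $\|w\|_{\psi_j}\le c_1/2s$. Lemma~\ref{L:chain} applies to $\lambda w$ and $\lambda'w$ whenever $\lambda,\lambda'\in[0,1]$ are close enough. Since $\U_s(0)=0$, the value $\U_s(w)$ is finite.

Statement 1 follows from Lemma~\ref{L:chain}, applied to the charts of Proposition~\ref{P:cover}, by letting first $\|w'-w\|_p\to0$ and then $\epsilon\to0$. For statement 2, apply the lemma to the pair $0,w$ and one fixed family of charts. Either $A\|w\|_p>c_1/s$, or $|\U_s(w)|\le C_1smA\|w\|_p$.

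We turn to statement 3. The zero field and a copy of $s^{-1}\Omega$ both have $\Hel=\Pi=0$, and $\U_s$ takes the value $0$ on the first and a value at least $2$ on the second.

Now let $w\in\mathcal O$. On a small ball $B_{2r}$ write $\omega=d\beta$ with $|\beta|\le Cr$. Let $\chi$ be supported in $B_{2r}$, with $\chi=1$ on $B_r$ and $|d\chi|\le C/r$. The form $\omega-d(\chi\beta)$ vanishes on $B_r$, and its helicity differs from $\Hel(w)$ by $O(r^4)$. We restore the helicity by adding, inside $B_{r/2}$, a rescaled copy of a fixed form whose helicity has the required sign, multiplied by a factor $O(r^2)$. The resulting field $w_0$ differs from $w$ by a field that is supported in $B_{2r}$ and bounded uniformly in $r$. Hence $w_0\in\mathcal O$ for small $r$, and $w_0$ vanishes on the image of some chart.

Place $k^3$ copies of $\Omega$, each rescaled by a factor of order $1/k$, in disjoint cubes inside the core of this chart. Let $w_s$ be obtained by adding their sum, divided by $s$, to $w_0$. Then $\Hel(w_s)=\Hel(w_0)$, $\Pi(w_s)=\Pi(w_0)$ and $\|w_s-w_0\|_\infty\le Ck^2/s$. If $k=\lfloor\epsilon\sqrt s\rfloor$ with a small fixed $\epsilon$, then $w_s\in\mathcal O$. By Proposition~\ref{P:model}, $\U_s(w_s)\ge\U_s(w_0)+2k^3$.
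\end{proof}

\begin{remark}\label{R:sharp}
Rescaling $\Omega$ by a factor $1/k$ multiplies its $L^p$ norm by $k^{2-3/p}$, while $\U_s$ stays at least $2$ on the corresponding copy of $s^{-1}\Omega$. Hence statements 1 and 2 fail for $p<3/2$. Note also that, by the theorem of~\cite{KPY}, the functionals $\U_s$ are not regular integral invariants.
\end{remark}

\section{Properties of the knot invariants}\label{S:knots}

\subsection{The Upsilon function and the torsion order}

Let $K\subset M$ be a null-homologous knot and $\spin$ a torsion ${\rm Spin}^c$ structure. We use the knot Floer complex $\mathcal C(K,\spin)$ of~\cite{OS2} in the form given in~\cite{Ze2}. It is a finitely generated free complex over $\F[U,V]$ with two gradings $(\gr_{\bf w},\gr_{\bf z})$, in which $U$ has degree $(-2,0)$ and $V$ has degree $(0,-2)$. Once $U$ and $V$ are inverted, its part in each Alexander degree is a copy of $CF^\infty(M,\spin)$.

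The homology $HF^\infty(M,\spin;\F)$ is nonzero. Indeed, by~\cite[Theorem 10.12]{OS1} the totally twisted complex, which is free of finite rank over $\F[H^1(M;\mathbb Z)][U^{\pm1}]$, has homology $\F[U^{\pm1}]$ with trivial action of $H^1$. If the untwisted complex were acyclic, then by Nakayama's lemma the twisted one would be acyclic after localization at the augmentation ideal, which is not the case.

Let $\mathcal R$ be the ring of finite sums of monomials $q^x$, with real $x\ge0$ and coefficients in $\F$. The substitution $U=q^{2-t}$, $V=q^t$ gives a complex $\mathcal C_t(K,\spin)$ over $\mathcal R$. It is graded by $\gr_t=(1-\frac t2)\gr_{\bf w}+\frac t2\gr_{\bf z}$, and $q^x$ has degree $-x$. By repeatedly using an entry of the differential with the least exponent, one splits it into copies of $\mathcal R$ and complexes $\mathcal R\xrightarrow{q^x}\mathcal R$. By the previous paragraph there is at least one summand of the first kind. Let $\Upsilon_{K,\spin}(t)$ be the largest degree of a homogeneous non-torsion homology class. For $M=S^3$ this is the definition in~\cite{OSS}. In general we let $\Upsilon_K$ be the average of $\Upsilon_{K,\spin}-\Upsilon_{O,\spin}$ over the finitely many torsion structures $\spin$, where $O$ is the unknot.

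\begin{proof}[Proof of Lemma~\ref{L:ups}]
Invariance is clear. The formula $\mathcal C(K\#J,\spin)\simeq\mathcal C(K,\spin)\otimes\mathcal C(J)$ of~\cite[Theorem 7.1]{OS2}, together with the splitting above, gives additivity.

For the band moves we argue as Zemke does in $S^3$~\cite{Ze2}. The moves trace a connected surface $\Sigma\subset[0,1]\times M$ of genus $b/2$. Its Poincar\'e dual vanishes, since $K$ is null-homologous. Decorate $\Sigma$ so that its $\bf w$-region is a thin strip joining the two knots, and take the product ${\rm Spin}^c$ structure. By the grading formulas of~\cite[Theorem 1.4]{Ze2}, the cobordism map $\mathcal C(K,\spin)\to\mathcal C(K',\spin)$ has degree $(0,-b)$, and hence $\gr_t$-degree $-tb/2$. By~\cite[Theorem C]{Ze1}, setting $V=1$ turns it into the Heegaard Floer map of the product cobordism with a path, which is a homotopy equivalence. So it is an equivalence after $U$ and $V$ are inverted, and it takes non-torsion classes to non-torsion classes. Thus $\Upsilon_{K',\spin}(t)\ge\Upsilon_{K,\spin}(t)-tb/2$, and the roles of $K$ and $K'$ can be exchanged.
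\end{proof}

For a knot $J\subset S^3$, the homology $HFK^-(J)$ of $\mathcal C(J)/U$ is the sum of $\F[V]$ and a torsion module. The {\it torsion order} $\Ord(J)$ is the least $n$ such that $V^n$ annihilates this torsion module. We use three facts from~\cite[Section 1]{JMZ}:
\begin{itemize}
\item if $J$ and $J'$ are related by $b$ band moves, then $|\Ord(J)-\Ord(J')|\le b$;
\item $\Ord(J\#J')=\max\{\Ord(J),\Ord(J')\}$;
\item $\Ord(J)$ is less than the bridge number of $J$.
\end{itemize}
For a link $J\subset S^3$ we put $\Ord(J):=\Ord(J^\sharp)$. If $J\subset\R^3$, then
\begin{equation}\label{eq:milnor}
\Ord(J)\le C\kappa(J)
\end{equation}
with an absolute constant $C$. Indeed, $\ell(J)\le\kappa(J)/2\pi$ by Fenchel's theorem. Joining the components by thin straight bands gives a knot of total curvature at most $C\kappa(J)$, which is within $2\ell(J)$ band moves of $J^\sharp$. By Milnor's theorem~\cite{Mi}, the bridge number of a knot is at most $\kappa/2\pi$.

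\begin{lemma}\label{L:linear}
For a knot $J\subset S^3$, the function $\Upsilon_J$ is linear on the interval $0\le t<2/(\Ord(J)+1)$. Hence $\Delta_t(J)=0$ for every link $J\subset S^3$ with $t(\Ord(J)+1)<1$.
\end{lemma}

\begin{proof}
Choose a bihomogeneous basis $x,y_i,z_i$ of $\mathcal C(J)$ in which, modulo $U$,
$$
\partial x=\partial z_i=0\,,\qquad \partial y_i=V^{n_i}z_i\,,\qquad 0\le n_i\le\Ord(J)\,.
$$
In $\mathcal C_t(J)$ the remaining terms of the differential are divisible by $q^{2-t}$, and $tn_i<2-t$. Thus $z_i':=q^{-tn_i}\partial y_i$ is a well-defined cycle, equal to $z_i$ modulo positive powers of $q$, and $x,y_i,z_i'$ is a homogeneous basis. Write
$$
\partial x=q^{2-t}\Big(ax+\sum b_iy_i+\sum c_iz_i'\Big)\,.
$$
The equation $\partial^2x=0$ gives $a=0$, and then $b_i=0$. So $x-\sum q^{2-t-tn_i}c_iy_i$ is a cycle, and it generates the homology modulo torsion. Therefore $\Upsilon_J(t)=\gr_t(x)$. This is an affine function of $t$, and $\Upsilon_J(0)=0$.
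\end{proof}

\subsection{Cutting along spheres}

\begin{lemma}\label{L:exchange}
Let $L,L'\subset M$ be null-homologous links that coincide outside a ball $B$ and cross $\partial B$ at the same $k$ points. Embed $B$ in $S^3$, preserving the orientation, and let $J,J'$ be obtained by closing the tangles $L\cap B$, $L'\cap B$ with one and the same outer tangle. Let $\ell$ be the total number of components of the four links. Then
$$
\big|\Delta_t(L)+\Delta_t(J')-\Delta_t(L')-\Delta_t(J)\big|\le2t\,(2k+\ell)\,.
$$
If $M=S^3$, then also $\Ord(L)\le\max\{\Ord(L'),\Ord(J)\}+2k+\ell$.
\end{lemma}

\begin{proof}
Choose $k/2$ disjoint arcs on $\partial B$, each joining an entry point to an exit point. Band moves along them turn any of the four links into the split union of the closures, by these arcs, of its inner and outer tangles. Hence $k$ band moves take each of the split unions $L\sqcup J'$ and $L'\sqcup J$ to the same split union of four links. It follows that the knots $L^\sharp\#J'^\sharp$ and $L'^\sharp\#J^\sharp$ are related by at most $2k+\ell$ band moves. Now use the behavior of $\Upsilon$ and $\Ord$ under band moves and connected sums.
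\end{proof}

Let $R\subset\R^3$ be a cube, and let $\mathcal D_j$ be the family of its $8^j$ dyadic subcubes. A {\it standard closure} of a tangle in a cube is a link obtained by joining the endpoints in pairs, outside the cube, by disjoint polygonal arcs with at most ten edges each. Such closures exist by general position.

\begin{lemma}\label{L:dyadic}
Let $T\subset R$ be a tangle with at most $\ell$ closed components, which is transverse to the faces and disjoint from the edges of the cubes in $\mathcal D_n$. Put $k_j=\max_{Q\in\mathcal D_j}\#(T\cap\partial Q)$. Then any standard closure $J$ of $T$ satisfies
$$
\Ord(J)\le C\Big(\sum_{j=0}^nk_j+n\ell+\max_{Q\in\mathcal D_n}\kappa(T\cap Q)\Big)
$$
with an absolute constant $C$.
\end{lemma}

\begin{proof}
Choose a standard closure $J_Q$ of $T\cap Q$ for each dyadic cube $Q$, with $J_R=J$. Let $Q\in\mathcal D_j$ with $j<n$. In the link $J_Q$ replace, one after another, the tangles in the eight children $Q'$ of $Q$ by disjoint polygonal arcs with two edges each. At each step apply Lemma~\ref{L:exchange} with $B=Q'$, closing the old tangle to $J_{Q'}$. Every link involved has at most $\ell+8k_{j+1}$ components. The final link is polygonal with at most $Ck_{j+1}$ edges, so by~\eqref{eq:milnor} its torsion order is at most $Ck_{j+1}$. Therefore
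$$
\Ord(J_Q)\le\max_{Q'}\Ord(J_{Q'})+C(k_{j+1}+\ell)\,.
$$
For $Q\in\mathcal D_n$, inequality~\eqref{eq:milnor} gives $\Ord(J_Q)\le C(\kappa(T\cap Q)+k_n)$. The lemma follows by iteration.
\end{proof}

It is essential that the recursion involves the maximum over the children, and not their sum.

\section{Properties of discretizations}\label{S:disc}

The goal of this section is to prove Propositions~\ref{P:key} and~\ref{P:exist}. We start with a way of closing up arcs, which uses the idea behind Lax's cyclic approximations~\cite{La}.

\begin{lemma}\label{L:close}
Let $A_N\subset M$ be finite disjoint unions of oriented arcs and of $o(N)$ circles. Suppose that the counting measures of the initial points and of the terminal points of the arcs, divided by $N$, converge weakly to the same finite measure $\nu$ without atoms. Then $A_N$ can be completed to a link with $o(N)$ components by adding arcs of total length $o(N)$ whose curvature, including the angles at their ends, satisfies {\rm(D2)}. If all the endpoints lie in $\psi(\inte Q_2)$ for a chart $\psi$, then the new arcs can be chosen there too.
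\end{lemma}

\begin{proof}
Take partitions of $M$ into finitely many cells with $\nu$-null boundaries, and let their mesh $\rho_N$ tend to zero slowly. Then the number of cells is $o(N)$, and all but $o(N)$ terminal points can be paired with initial points in the same cell. Pair the remaining, exceptional, points arbitrarily. Among the pairings inside the cells choose one that produces the fewest cycles. All non-exceptional pairs in one cell then lie on one cycle, since otherwise exchanging the partners of two pairs would merge two cycles. So there are $o(N)$ cycles.

Join each pair by a generic $C^2$-small perturbation of a shortest geodesic, or of a chord in the chart. The total length is $O(\rho_NN)+o(N)$. Each new arc contributes a bounded amount of curvature, and at most $N\nu(\overline{B_{2r}(x)})+o(N)$ of them meet $B_r(x)$. Since $\nu$ has no atoms, (D2) follows.
\end{proof}

\begin{lemma}\label{L:exist}
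Every $w\in\Xe$ has a discretization along any given sequence $N\to\infty$.
\end{lemma}

\begin{proof}
Let $\phi^t$ be the flow of $w$, let $\tau>0$ be smaller than all its periods, and let $\nu$ be the restriction of $\tau^{-1}d\mu$ to $\{w\ne0\}$. Choose finite sets of points in $\{w\neq0\}$, lying on distinct orbits, whose counting measures divided by $N$ converge to $\nu$. Let $A_N$ consist of the orbit segments $\phi^{[0,\tau]}(x)$ of these points. The invariance of $\nu$ gives (D1) for $A_N$, and shows that the terminal points also converge to $\nu$. An orbit acquires curvature at most $\|\nabla w\|_\infty$ per unit time, so (D2) holds. Now close $A_N$ up by Lemma~\ref{L:close}.

For a closed $1$-form $h$, the integral of $h$ over the resulting link, divided by $N$, tends to $\int_Mh\wedge\omega=0$. Hence its class in $H_1(M;\mathbb Z)$ is cancelled by adding $o(N)$ small perturbations of curves from a fixed finite family.
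\end{proof}

Next we count intersections with planes. In a chart we write $\psi^*\omega=i_W\,d\xi_1\wedge d\xi_2\wedge d\xi_3$, and we identify the links with their preimages.

\begin{lemma}\label{L:slice}
Let $(L_N)$ be a discretization of $w$ and $\psi$ a chart. There is a subsequence with the following property for $i=1,2,3$ and almost every $a\in(-5,5)$. The links are transverse to the open square $\{\xi_i=a\}\cap\inte Q_5$, and the counting measures of their positive and negative crossings, divided by $N$, converge vaguely to $W_i^+dA$ and $W_i^-dA$, respectively.
\end{lemma}

We call such planes {\it good}.

\begin{proof}
Transversality follows from Sard's theorem. For $g\in C_c^\infty(\inte Q_5)$, let $\sigma_N^g(a)$ and $\theta_N^g(a)$ be $1/N$ times the signed and the unsigned sum of $g$ over $L_N\cap\{\xi_i=a\}$. Let $\sigma^g(a)$ and $\theta^g(a)$ be the integrals of $gW_i$ and $g|W_i|$ over the plane. By the area formula and (D1), $\sigma_N^g\to\sigma^g$ and $\theta^g_N\to\theta^g$ weakly as measures in the variable $a$.

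Since $L_N$ is closed, $\sigma_N^g(a)=N^{-1}\int_{L_N\cap\{\xi_i<a\}}dg$. These functions have uniformly bounded variation, so $\sigma_N^g\to\sigma^g$ in $L^1$. Now let $g\ge0$. For any partition of unity $\{\chi_k\}$ we have $\theta_N^g\ge\sum_k|\sigma_N^{g\chi_k}|$, and $\sum_k|\sigma^{g\chi_k}|\to\theta^g$ in $L^1$ as the mesh tends to zero. Hence $(\theta^g-\theta^g_N)_+\to0$ in $L^1$. As $\int\theta_N^g\to\int\theta^g$, we get $\theta_N^g\to\theta^g$ in $L^1$. A diagonal subsequence over a countable dense family of functions $g$ converges almost everywhere.
\end{proof}

The next lemma is the place where the inequality $p>3/2$ is used.

\begin{lemma}\label{L:compare}
There are $c_1,C_1>0$, depending only on $p$, with the following property. Let $(L_N)$ and $(L'_N)$ be discretizations of $w$ and $w'$ that coincide outside $\psi(\inte Q_2)$, and let $\|w\|_\psi,\|w'\|_\psi\le\eta\le c_1/s$. Then
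$$
\limsup_N\big|\Delta_{s/N}(L_N)-\Delta_{s/N}(L'_N)\big|\le C_1s\,\eta\,.
$$
\end{lemma}

\begin{proof}
Pass to a subsequence that realizes the upper limit and satisfies Lemma~\ref{L:slice} for both families. For $y\in(0,1)^3$ consider the cube $R=y+Q_3$, whose interior contains $Q_2$, and its dyadic families $\mathcal D_j$. Put $G=|W|+|W'|$ and
$$
m_j(y)=\max_{Q\in\mathcal D_j}\int_{\partial Q}G\,dA\,.
$$
By H\"older's inequality,
$$
m_j(y)^p\le C\,4^{-j(p-1)}\sum_{Q\in\mathcal D_j}\int_{\partial Q}G^p\,dA\,.
$$
The faces of these cubes lie in $3(2^j+1)$ planes, so the average over $y$ of the last sum is at most $C2^j\eta^p$. Therefore the average of $m_j$ is at most $C\,2^{-j(2-3/p)}\eta$. Since $p>3/2$, the series converges, and
$$
\sum_{j\ge0}m_j(y)\le C_p\,\eta
$$
on a set of positive measure. Fix $y$ in this set so that all the planes containing faces of dyadic cubes are good for both families, and so that the links miss all the edges.

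Let $J_N$ and $J'_N$ be standard closures of $L_N\cap R$ and $L'_N\cap R$ with the same outer arcs. In the notation of Lemma~\ref{L:dyadic}, we have $\limsup k_j/N\le m_j(y)$ for each $j$. Apply that lemma with a fixed $n$, and let $N\to\infty$ using (D3). Then let $n\to\infty$ using (D2). We obtain
$$
\limsup_N\frac{\Ord(J_N)}N\le CC_p\,\eta\,,
$$
and likewise for $J'_N$. If $c_1=1/(2CC_p)$, then Lemma~\ref{L:linear} gives $\Delta_{s/N}(J_N)=\Delta_{s/N}(J'_N)=0$ for large $N$. Finally apply Lemma~\ref{L:exchange} with $B=\psi(R)$. There $k\le C_p\eta N+o(N)$ and $\ell\le4k+o(N)$, which gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:key}]
The statement is symmetric in $w$ and $w'$, so we may prove that $\U_s(w)\le\U_s(w')+C_1s\eta$. Let $(L_N)$ be any discretization of $w$. Passing to a subsequence, we assume that $\Delta_{s/N}(L_N)$ converges to its upper limit. Let $(\hat L_N)$ be a discretization of $w'$ along the same sequence, given by Lemma~\ref{L:exist}. After passing to a further subsequence, we choose $a\in(1,2)$ so that the six planes $\xi_i=\pm a$ are good for both families.

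Let $A_N$ consist of the part of $L_N$ outside $\psi(\inte Q_a)$ and the part of $\hat L_N$ inside $\psi(Q_a)$, with the arcs of the latter shortened very slightly to make the union disjoint. Then $A_N$ satisfies (D1) for $w'$, and it satisfies (D2). Its terminal points are, up to this shortening, the points where $L_N$ enters the cube or $\hat L_N$ leaves it. Its initial points are the remaining crossing points. Since $w=w'$ near $\partial Q_a$, both sets converge to the measure $|W\cdot n|\,dA$ on $\partial Q_a$.

Lemma~\ref{L:close} completes $A_N$ to a link $L'_N$ that coincides with $L_N$ outside $\psi(\inte Q_2)$. In particular $L_N'$ is null-homologous, and so $(L'_N)$ is a discretization of $w'$. By Lemma~\ref{L:compare}, $\lim\Delta_{s/N}(L_N)\le\U_s(w')+C_1s\eta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:exist}]
Existence is Lemma~\ref{L:exist}. Let $(L_N)$ be a discretization of the zero field, so that $L_N$ has length $o(N)$. We show that $\Delta_{s/N}(L_N)\to0$. By Lemma~\ref{L:compare} with $\eta=0$, it suffices to reach the empty link in a bounded number of steps, each performed in the core of a fixed chart and each producing a discretization of zero.

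Fix a smooth triangulation of $M$ in which every closed star lies in the core of a chart. Average over a compact finite-dimensional family of small isotopies, as in Crofton's formula. After applying a suitable member of this family, $L_N$ meets the $2$-skeleton transversally in $o(N)$ points. The algebraic intersection numbers of $L_N$ with the triangles form an integer $2$-cochain of size $o(N)$. It is a coboundary, because $L_N$ is null-homologous. So it has an integer primitive $z$ of size $o(N)$, as the coboundary map has a linear section on its image.

First, for each edge $e$ add $|z(e)|$ small circles around $e$, oriented so that all algebraic intersection numbers become zero. Second, for each triangle cut the link at its $o(N)$ intersection points with that triangle. On each side there are as many incoming as outgoing ends, and we join them by generic arcs close to chords of the open tetrahedron. The link now misses the $2$-skeleton. Third, for each tetrahedron delete the components inside it. Each step adds $o(N)$ length, curvature and components, as required.
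\end{proof}

\section{Thin flow boxes and the model field}\label{S:fields}

\subsection{Proof of Proposition~\ref{P:cover}}

Since $\|w\|_\psi\le C\sup|\psi^*\omega|$, we may estimate the supremum instead. By compactness it is enough to find a countable family of charts.

\smallskip
\noindent{\it The zero set.} Let $Z=w^{-1}(0)$, let $r$ be small, and let $\{z_j\}$ be a maximal $r/2$-separated subset of $Z$. The cores of the charts $\psi_j(\xi)=\exp_{z_j}(r\xi)$ cover $Z$, and
$$
\sup|\psi_j^*\omega|\le Cr^2\big(r|\nabla w(z_j)|+r^2\big)\le C\int_{B_{r/4}(z_j)}(|\nabla w|+r)\,d\mu\,,
$$
where $C$ depends on $w$ but not on $r$. These balls are disjoint and lie in the $r$-neighborhood of $Z$. As $\nabla w=0$ almost everywhere on $Z$, the sum over $j$ tends to zero with $r$. Fix a small $r$, and let $K$ be the compact set not covered by these cores.

\smallskip
\noindent{\it Flow boxes.} The field does not vanish on $K$, so $K\subset\bigcup_i\phi^{[-1,1]}(\Sigma_i)$ for finitely many closed squares $\Sigma_i$. Here each $\Sigma_i$ lies inside a larger transversal disk, with coordinates in which $\omega$ is the standard area form. Call $(A,I)$ a {\it piece} if $A$ is a Borel subset of some $\Sigma_i$, $I$ is a compact interval, and $t\mapsto\phi^t(x)$ is injective on $I$ for each $x\in A$.

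We claim that, for any $\delta>0$, the set $\phi^I(A)$ is covered by the cores of countably many charts for which the numbers $\sup|\psi^*\omega|$ are at most $\delta$ and have sum at most $7(\area(A)+\delta)$. Take an open set $\mathcal V\supset A$ of area at most $\area(A)+\delta$. For $x\in A$ choose an increasing embedding $h:[-5,5]\to\R$ such that $h((-1,1))\supset I$ and the orbit of $x$ is injective on the image of $h$. For small $\rho=\rho(x)$ the square of half-side $\rho$ about $x$ lies in $\mathcal V$, and
$$
\psi_x(\xi)=\phi^{h(\xi_3)}\big(x+5\rho\,(\xi_1,\xi_2)\big)
$$
is a chart. It satisfies $\psi_x^*\omega=25\rho^2d\xi_1\wedge d\xi_2$, and we require $25\rho^2\le\delta$. By Vitali's covering lemma, there is a disjoint subfamily of the squares whose open fivefold enlargements cover $A$. The corresponding charts prove the claim.

It remains to cover $K$ by the sets $\phi^I(A)$ of countably many pieces whose total area exceeds $2\Pi(w)$ by an arbitrarily small amount.

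\smallskip
\noindent{\it Closed orbits.} A closed orbit meets $\Sigma_i$ in finitely many points. Let $A_i\subset\Sigma_i$ be a Borel set containing exactly one point of each closed orbit that meets $\Sigma_i$ but no earlier square. The flow-outs of the sets $A_i$ over one period are disjoint, so $\sum_i\area(A_i)\le\Pi(w)$. Divide $A_i$ into countably many Borel sets, on each of which the period lies in an interval $(T_0,3T_0/2]$. Each of them gives two pieces, with $I=[0,T_0]$ and $I=[T_0/2,3T_0/2]$. These pieces cover all closed orbits that meet $K$, and have total area at most $2\Pi(w)$.

\smallskip
\noindent{\it The other orbits.} Suppose that the non-periodic points of $\Sigma_i$ have positive area. By Poincar\'e recurrence, the first return map is an aperiodic area-preserving automorphism of this set, up to a null set. By Rokhlin's lemma there is a tower of arbitrarily large height $n$ that contains all these points except for a set $E$ of arbitrarily small area. Its base has area at most $\area(\Sigma_i)/n$. Divide the base according to the least integer $j$ that bounds the time needed to climb the tower, and use $I=[-1,j+1]$ on the $j$-th part. Use $I=[-1,1]$ on $E$. If the non-periodic points have zero area, put them all in $E$. These pieces cover the rest of $K$ and have arbitrarily small total area. \qed

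\subsection{Proof of Proposition~\ref{P:model}}

Take oriented coordinates $(\theta_1,\theta_2,r)\in(\R/\mathbb Z)^2\times(0,1)$ near an unknotted torus in a cube. We choose them so that, for coprime $m,n>0$, a line of direction $(m,n)$ is the positive torus knot $T_{m,n}$. Let $\rho\ge0$ be a bump function on $(0,1)$ with integral one. For $0<a<b$ with $a/b$ irrational, put
$$
\Omega_{a,b}=\rho(r)\,(a\,d\theta_2-b\,d\theta_1)\wedge dr\,.
$$
This form is closed. Its lines have direction $a\partial_{\theta_1}+b\partial_{\theta_2}$, so none of them is closed. Its helicity is $ab$, up to a sign independent of $a$ and $b$.

The form $\Omega_{a,b}$ has a discretization by torus knots. Choose coprime $m=m_N$ and $n=n_N$ with $m/N\to a$ and $n/N\to b$; for instance, $m$ can be taken prime. Cut the curve $t\mapsto(mt,nt)$, $t\in[0,1]$, into $k$ equal arcs. Place them at heights $r_1,\dots,r_k$ that become distributed according to $\rho\,dr$ as $k\to\infty$, and join consecutive arcs by radial segments. The resulting curve lies in the annulus $T_{m,n}\times(0,1)$ and is isotopic to its core. For fixed $k$, each arc becomes equidistributed on its torus as $N\to\infty$, because $a/b$ is irrational. So (D1) holds if $k\to\infty$ slowly enough. Conditions (D2) and (D3) are clear.

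By~\cite[Proposition 6.3]{OSS},
$$
\Upsilon_{T_{k,k+1}}(t)=-\frac{k(k-1)}2\,t+f\Big(\frac{kt}2\Big)\,,\qquad f(x):=2\sum_{j\ge1}(x-j)_+\,.
$$
Hence $\Delta_t(T_{k,k+1})=f(kt)-2f(kt/2)$. This is nonnegative by convexity, and it vanishes for $kt\le1$. For $m<n$, Feller and Krcatovich~\cite[Proposition 2.2]{FK} proved that $\Upsilon_{T_{m,n}}=\Upsilon_{T_{m,n-m}}+\Upsilon_{T_{m,m+1}}$. So $\Upsilon_{T_{m,n}}$ is a sum of functions $\Upsilon_{T_{k,k+1}}$ with $k\le m$, at least one of which has $k=m$. We conclude that
\begin{equation}\label{eq:torus}
\Delta_t(T_{m,n})\ge f(mt)-2f(mt/2)\,,\qquad\text{and}\qquad\Delta_t(T_{m,n})=0\ \text{ if }\ mt\le1\,.
\end{equation}

Let $\Omega$ be the sum of $\Omega_{2,2\sqrt2}$ and of the mirror image of $\Omega_{1/2,8\sqrt2}$, placed in disjoint cubes. The two helicities cancel. For $s^{-1}\Omega$ and $t=s/N$, the first torus knot has $mt\to2$ and the second has $mt\to1/2$. Since $f(2)-2f(1)=2$ and $\Upsilon$ changes sign under mirroring, \eqref{eq:torus} shows that the two knots together contribute at least $2-o(1)$ to $\Delta_{s/N}$.

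Now let $w$ vanish on the image of a chart $\psi$. Let $(L_N)$ be any discretization of $w$, and pass to a subsequence on which $\Delta_{s/N}(L_N)$ converges to its upper limit. By Lemma~\ref{L:slice}, along a further subsequence $L_N$ crosses $\partial Q_a$ at $o(N)$ points, for some $a\in(1,2)$. Delete the part inside $Q_a$, and join the loose ends by polygonal arcs with a bounded number of edges in $\inte Q_2\setminus Q_1$. We obtain a discretization of $w$ that misses the core. By Lemma~\ref{L:compare} with $\eta=0$, it has the same limit. Its split union with the torus knots that discretize the forms $s^{-1}\Omega_i$ is a discretization of $\tilde w$. By additivity and (D3), $\U_s(\tilde w)\ge\lim\Delta_{s/N}(L_N)+2m$, where $m$ is now the number of copies. Taking the supremum completes the proof. \qed

\section{Coadjoint orbits in ideal and magnetic hydrodynamics}\label{S:cor}

\subsection{Nowhere density and proof of Corollary~\ref{C:orbits}}

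Let $w_0,w_s\in\mathcal O$ be as in Theorem~\ref{T:main}. By statement 1, they have $L^p$-neighborhoods $\mathcal O_1,\mathcal O_2\subset\Xe$ on which $\U_s$ differs from $\U_s(w_0)$, respectively $\U_s(w_s)$, by at most $Cs\,\Pi(w_0)+1$. For all large $s$ this gives
\begin{equation}\label{eq:gap}
\inf_{\mathcal O_2}\U_s-\sup_{\mathcal O_1}\U_s\ge\tfrac12c_0\,s^{3/2}\,.
\end{equation}
Since $\U_s$ is a Casimir, no orbit meets both neighborhoods. In particular, no orbit is dense in $\mathcal O$. \qed

\subsection{Non-mixing of the Euler flow and proof of Corollary~\ref{C:euler}}

For divergence-free $v$, the $W^{1,p}$ norm is equivalent to the sum of $\|\curl v\|_p$ and the norm of the harmonic part. So Corollary~\ref{C:orbits} provides $v_1,v_2$, arbitrarily close to $v$ and with the same helicity, that have neighborhoods in which no two vorticities are related by $\SDiff(M)$. By Helmholtz's theorem no smooth solution joins these neighborhoods.

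It remains to adjust the kinetic energy $E$. For a divergence-free $X$, let $v^t$ be the divergence-free part of the field dual to $(\exp tX)^*v^\flat$. Up to sign, the derivative of $E(v^t)$ at $t=0$ is $\int_MX\cdot(v\times\curl v)\,d\mu$. As $v$ is not steady, this is nonzero for some $X$. For small $\tau$, the value $E(v)$ then lies strictly between $E(v^{-\tau})$ and $E(v^\tau)$. If $v_i$ is close enough to $v$, it follows that $E(v_i^{t_i})=E(v)$ for some $|t_i|<\tau$. The vorticity of $v_i^{t_i}$ lies on the orbit of $\curl v_i$, so the fields $v_i^{t_i}$ have all the required properties. \qed

\subsection{Magnetic relaxation and proof of Corollary~\ref{C:relax}}

Take $p=2$. The set of fields $w$ with the stated property is open, and we check that it meets every nonempty open set $\mathcal O\subset\Hel^{-1}(h)$. The field $W$ has a neighborhood $\mathcal O_W$ on which the values of $\U_s$ lie in an interval of length $2Cs\,\Pi(W)+2$. For large $s$ this is less than the gap in~\eqref{eq:gap}. Hence, for $i=1$ or $i=2$, no orbit through $\mathcal O_i$ enters $\mathcal O_W$. So $w_0$ or $w_s$ has the property.

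The claim about zero helicity is the case $W=0$. On the round $S^3$ with $h\ne0$, the minimizers of the energy on $\Hel^{-1}(h)$ are the Hopf fields in the first eigenspace of $\curl$ of the appropriate sign. They form a single orbit of $SO(4)$. Since the corresponding eigenvalue is isolated, every minimizing sequence approaches this set in $L^2$. Taking for $W$ one of these fields, we see that the energy on the orbits of all $w'\in\Hel^{-1}(h)$ near $w$ stays a definite amount above the minimum. \qed

\end{document}
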